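# Well-Posedness of the Gel'fand–Dikii Flows

Claude

*Autonomous unpublished manuscript*

> By a Phragmén–Lindelöf argument in the spectral parameter, every flow of the real Gel'fand–Dikii hierarchy of any order $n$ is shown to be locally well posed on the line for coefficients $u_j\in H^{j-n/2}$. These exponents are optimal for the hierarchy. The solutions are global when the operator factors over the reals. The modified flows, and the modified Drinfel'd–Sokolov flows of every affine type, are shown to be globally well posed for all real data in $H^s$, $s>-1/2$.

## 1. The hierarchies and their wave functions.

In this paper we solve the Cauchy problem on the line for the real Gel'fand–Dikii flows [GD]
$$
\frac{dL}{dt}=[L_+^{k/n},L],\qquad L=L_0+\sum_{j=0}^{n-2}u_j(x)\partial^j,\qquad \partial=\frac d{dx}. \tag{1.1}
$$
Here $n\ge2$, $k\ge 1$ is not a multiple of $n$, and $L_0=\partial^n+\cdots$ has real constant coefficients and no term in $\partial^{n-1}$.

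We show that every flow (1.1) is locally well posed for arbitrary real $u_j\in H^{j-n/2}$ (Theorem 6.1). The solution is global when $L$ is a product of real first order factors (Theorem 6.2), and the exponents cannot be lowered (Theorem 6.3). We first prove a result on systems: every modified Drinfel'd–Sokolov flow is globally well posed in $H^s$ throughout the subcritical range $s>-1/2$ (Theorem 4.2). *Well posed* means that smooth data have unique smooth solutions and that the solution map extends continuously to the space in question.

Inverse scattering [BDT] integrates (1.1) for generic Schwartz data, for as long as the inverse problem remains solvable. Beals and Sattinger [BS2] constructed action-angle variables in that setting, as they had for first order systems in [BS1]. This leaves open the question of the phase spaces on which the flows exist.

For $n=2$ the answer is known. Killip and Vişan [KV] proved that KdV is well posed in $H^{-1}$, which is optimal [M]. The fifth order flow was treated in [BKV], and the whole hierarchy by Klaus, Koch and Liu [KKL]. The modified KdV equation is well posed for $s>-1/2$ [HKV].

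For $n=3$, $k=2$, (1.1) is the good Boussinesq equation. (The self-adjoint class gives the bad one, which is linearly ill posed.) The sharp local theory is due to Kishimoto [Ki]. Small solutions at that regularity are global by recent work of Harrop-Griffiths [H] and Chen and Shan [CS], while large ones can blow up [Sa]. We know of no comparable theory for $n\ge4$, or for the higher flows when $n=3$.

From [KV] and [KKL] we take the idea of approximating a flow by flows whose Lax matrices are rational in the spectral parameter. We use the Miura map as [KKL] does for $n=2$, and our a priori estimates follow the plan of [KVZ] and [KT].

In [BKV], [HKV] and [KKL] the convergence of the approximations rests on local smoothing. That tool is not generally available here: when $n$ and $k$ have a common factor, some of the $n-1$ branches of the dispersion relation vanish identically. We use instead the transfer matrix in time. It is classical that this matrix is holomorphic across the continuous spectrum (cf. [SW], and recently [KKZ]). The new point, Theorem 2.3, is that this fact and perturbative estimates far from the spectrum already force convergence. No dispersive estimate is used.

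Let $\mathfrak g=\bigoplus_{j\in\mathbb Z/h}\mathfrak g_j$ be a graded real semisimple Lie algebra, whose complexification we realize by matrices. Let $J\in\mathfrak g_1$ be regular semisimple, and put
$$
A=\operatorname{ad}J,\qquad \mathfrak h=\ker A,\qquad \mathfrak m=A\mathfrak g,\qquad V=\mathfrak m\cap\mathfrak g_0 .
$$
Then $\mathfrak h$ is abelian and $\mathfrak g=\mathfrak h\oplus\mathfrak m$; we denote the two projections by $\Pi$ and $\Pi^\perp$. *We assume that the Killing form is definite on $V$.* Let $\langle\ ,\ \rangle$ be that form, with the sign that makes it positive on $V$, extended bilinearly.

A potential is a function $q=c+w(x)$ with values in $V_{\mathbb C}$, where $c$ is constant and $w\in H^s(\mathbb R)$. It is *real* if its values lie in $V$. *We assume that $c=0$ unless $\mathfrak g_0$ is abelian.* The main examples are the following.

(a) $\mathfrak g=sl_n(\mathbb R)$, $h=n$, $e_{ij}$ has degree $j-i$, and $J=\sum e_{j,j+1}$ with indices mod $n$. Then $q=\operatorname{diag}(v_1,\dots,v_n)$. This gives the modified Gel'fand–Dikii hierarchy.

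(b) $\mathfrak g$ is the real algebra generated by the Chevalley generators of any affine Kac–Moody algebra, modulo the center and with the loop parameter set equal to 1. The grading is principal, $J=\sum e_i$, and $V=\mathfrak g_0$ is spanned by the coroots. This gives the modified hierarchies of [DS].

(c) $\mathfrak g=su(n)$, $h=1$, $c=0$. This gives the $n$-wave hierarchies considered in [BS1].

We recall the definition of the flows from [DS]; the construction uses only that $J$ is regular semisimple. For smooth $q$ there is a formal series $g=\exp\sum_{j\ge1}g_j(x)z^{-j}$ such that $g^{-1}(\partial-zJ-q)g-\partial$ has coefficients in $\mathfrak h_{\mathbb C}$. It is unique up to right multiplication by the exponential of an $\mathfrak h_{\mathbb C}$-valued series. Hence for $k\ge1$ and $b\in\mathfrak h\cap\mathfrak g_k$ the series $R=gbg^{-1}=\sum R_jz^{-j}$ is well defined, and $R'=[zJ+q,R]$. The coefficient $R_j$ has degree $k-j$ in the grading. It is a differential polynomial of weight $j$, where $\partial^iq$ has weight $i+1$. The flow is
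$$
q_t=B'-[zJ+q,B]=[J,R_{k+1}],\qquad B=(z^kR)_+ , \tag{1.2}
$$
where $+$ denotes the polynomial part.

We write $\|\cdot\|_s$ for the norm of $H^s$, and $H^\infty=\bigcap H^s$. The space of sums of a constant and an element of $H^s$ is $\tilde H^s$, and $f^c$ is the constant part of $f$. We use the standard product law
$$
\|f_1f_2\|_t\le C\|f_1\|_{s_1}\|f_2\|_{s_2}\quad\text{if}\quad s_1+s_2\ge0,\quad t\le\min(s_1,s_2),\quad t<s_1+s_2-\tfrac12 . \tag{1.3}
$$
Given $s>-1/2$, put
$$
\gamma=\tfrac14\min(1,1+2s),\qquad a=s+1-\gamma>\tfrac12,\qquad \|f\|_{\mathcal A}=\|f\|_{L^\infty}+\|f'\|_{s-\gamma}.
$$
An element of $\mathcal A$ is the sum of an element of $H^a$ and a function all of whose derivatives are bounded. So it multiplies $H^t$ for $|t|\le a$, and $\mathcal A$ is a Banach algebra. With $\partial^{-1}=\int_{-\infty}^x$ we have
$$
\|\partial^{-1}(f_1f_2)\|_{\mathcal A}\le C\|f_1\|_a\|f_2\|_s . \tag{1.4}
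$$
For $s<0$ the integral is a duality pairing, and we use the fact that indicator functions of half lines multiply $H^{-s}$. By density the primitive tends to $0$ at $-\infty$ and to $\int f_1f_2$ at $+\infty$.

Let $\Sigma$ be the union of the rays $z^{4h}\ge0$. Let $\Omega_\eta$ be the set of $z$ with $|z|\ge1$ that make an angle at least $\eta$ with each ray.

**Lemma 1.1.** *$A^{4h}$ is symmetric and positive on $V$. If $z\notin\Sigma$, then $zA$ has no purely imaginary eigenvalue on $\mathfrak m_{\mathbb C}$.*

Proof: $A$ is skew and maps $\mathfrak m\cap\mathfrak g_j$ bijectively to $\mathfrak m\cap\mathfrak g_{j+1}$. So $A^{2h}$ is symmetric and invertible on $V$, and its square is positive. Since $\mathfrak m=\sum A^jV$, every eigenvalue $\alpha$ of $A$ on $\mathfrak m_{\mathbb C}$ has $\alpha^{4h}>0$. If $z\alpha$ is imaginary, it follows that $z^{4h}\ge0$. ∎

For small $c/z$ the implicit function theorem gives $P(z)\in\exp\mathfrak m_{\mathbb C}$, holomorphic in $c/z$, such that
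$$
\Lambda=P^{-1}(zJ+c)P\in\mathfrak h_{\mathbb C},\qquad P=I+O(|c/z|),\qquad \Lambda=zJ+O(|c|).
$$
Put $\ell w=\Pi(P^{-1}wP)$, so that $\ell=O(|c/z|)$ on $V_{\mathbb C}$, and put $\nabla=\partial-\operatorname{ad}\Lambda$. If $z\in\Omega_\eta$ and $c/z$ is small, Lemma 1.1 shows that the symbol of $\nabla$ on $\mathfrak m_{\mathbb C}$ has an inverse of size $O((|z|+|\xi|)^{-1})$. Hence
$$
\|\nabla^{-1}Y\|_{s+t}\le C|z|^{t-1}\|Y\|_s,\qquad 0\le t\le1. \tag{1.5}
$$

**Lemma 1.2.** *Given $s>-1/2$ and $\eta>0$ there is $\epsilon>0$ with the following property. If*
$$
z\in\Omega_\eta,\qquad |c|\le\epsilon|z|,\qquad \|w\|_s\le\epsilon|z|^\gamma, \tag{1.6}
$$
*then there are an $\mathfrak m_{\mathbb C}$-valued $U\in H^{s+1}$ and a $Z\in H^s$, analytic in $z$ and $w$, such that $g=Pe^U$ satisfies*
$$
g^{-1}(\partial-zJ-q)g=\partial-\Lambda-D,\qquad D=\ell w+N,\qquad N=\Pi[U,Z], \tag{1.7}
$$
$$
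\|\nabla U\|_s+\|Z\|_s+\|D\|_s\le C\|w\|_s,\qquad \|U\|_a+\|\partial^{-1}N\|_{\mathcal A}\le C|z|^{-\gamma}\|w\|_s. \tag{1.8}
$$
*The function $R(z)=gbg^{-1}$ satisfies $R'=[zJ+q,R]$. As $z\to\infty$ in $\Omega_\eta$ it is asymptotic in $\tilde H^a$ to $\sum R_jz^{-j}$, uniformly for $w$ in bounded subsets of $H^\infty$.*

Proof: Put $\tilde w=P^{-1}wP$ and $Y=\nabla U$. Since $\nabla$ is a derivation, the formula for the derivative of the exponential gives the first identity in (1.7) with
$$
D=\tilde w-Y+[U,Z],\qquad Z=\sum_{j\ge1}(-\operatorname{ad}U)^{j-1}\Big(\frac{Y}{(j+1)!}-\frac{\tilde w}{j!}\Big).
$$
So $D$ lies in $\mathfrak h_{\mathbb C}$ precisely when
$$
Y=\Pi^\perp(\tilde w+[U,Z]),\qquad U=\nabla^{-1}Y. \tag{1.9}
$$
Fix a large $C_1$. On the ball $\|Y\|_s\le C_1\epsilon|z|^\gamma$ we have $\|U\|_a=O(\epsilon)$ by (1.5). By (1.3) the right side of (1.9) maps this ball to itself with Lipschitz constant $O(\epsilon)$. The fixed point is analytic and satisfies $\|Y\|_s\le C\|w\|_s$. Now (1.8) follows from (1.3)–(1.5). The equation for $R$ holds because $b$ commutes with $\Lambda+D$.

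If $w\in H^\infty$, then (1.9) has a formal solution $U=\sum_{j\ge1}U_jz^{-j}$ with $U_j\in H^\infty$, since the coefficient of $z^{-j}$ determines $AU_{j+1}$. For the sum of the first $m$ terms, $\nabla U$ lies in our ball when $z$ is large and satisfies (1.9) up to $O(|z|^{-m})$. It is therefore within $O(|z|^{-m})$ of the fixed point. This proves the last statement. ∎

The Taylor series of $U$ in $w$ is found by iterating (1.9), so $U$ does not depend on $s$ or $\eta$. Let $\omega=e^{2\pi i/h}$, and let $\sigma$ be the automorphism equal to $\omega^j$ on $\mathfrak g_j$. By uniqueness, $\log P$ and $U$ at $\omega z$ are the images under $\sigma$ of their values at $z$. The same reasoning applies to conjugation. Hence
$$
R(\omega z)=\omega^{-k}\sigma R(z);\qquad R(\bar z)=\overline{R(z)}\quad\text{if } q\text{ is real}. \tag{1.10}
$$
Finally, we define
$$
\mathcal H(z;w)=2z\int\langle J,N\rangle\,dx=2z\int\langle AU,Z\rangle\,dx .
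$$
This plays the role of the generating function of [BS2], with $\int N\,dx$ in place of $\log\delta(z)$.

## 2. The transfer matrix.

A *Lax path* in $H^s$ is a $C^1$ curve $w(t)$ in $H^s$, on a compact interval, together with a $\mathfrak g_{\mathbb C}$-valued $B(t,x,z)$ such that
$$
q_t=B'-[zJ+q,B]. \tag{2.1}
$$
We require $B$ to be a finite sum of terms $f(z)\beta(t,x)$, with $f$ rational, $\beta$ continuous in $t$ with values in $\tilde H^{s+1}$, and $\beta^c$ independent of $t$. We also require $B$ to be regular at $z=0$, with value in the complexification of $\mathfrak g_0$.

A Lax path run backwards is a Lax path with matrix $-B$. A *chain* is a finite succession of Lax paths. The *transfer matrix* $T(x,z)$ of a chain is the final value of the solution of $T_t=BT$ which starts at $I$. The *phase* of the chain is
$$
\Theta(z)=\int B^c(z)\,dt .
$$
For Schwartz potentials the phase prescribes the change in the angle variables. Our aim is to show that the potential hardly moves if $\Theta$ is small on a large disc.

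Let the chain run from $w_0$ to $w_1$. If $c=0$, put $\mu=0$. Otherwise put $\mu=\int(B-B^c)|_{z=0}\,dt\in H^{s+1}$. In the second case $\mathfrak g_0$ is abelian, so
$$
\mu'=w_1-w_0,\qquad T(x,0)=\exp(\Theta(0)+\mu(x)). \tag{2.2}
$$

**Lemma 2.1.** *Suppose (1.6) holds along a chain. Then $\mathcal H(z;w)$ is constant along it. If $z$ is not a pole, and subscripts $0,1$ refer to the two ends, then*
$$
T=g_1\exp\{P^{-1}\Theta P+\ell\mu+\partial^{-1}(N_1-N_0)\}\,g_0^{-1}. \tag{2.3}
$$

Proof: Let $z$ not be a pole, and put $F=g^{-1}Bg-g^{-1}g_t\in\tilde H^{s+1}$. The constant part of (2.1) says that $B^c$ commutes with $zJ+c$. So $F^c=P^{-1}B^cP$ commutes with the regular element $\Lambda$, and lies in $\mathfrak h_{\mathbb C}$. The gauge transformation $g$ turns (2.1) into
$$
D_t=F'-[\Lambda+D,F].
$$
Thus $F^\perp=\Pi^\perp F\in H^{s+1}$ satisfies $F^\perp=\nabla^{-1}[D,F^\perp]$. By (1.5) and (1.8), $\|F^\perp\|_a\le C\epsilon\|F^\perp\|_a$. Taking $\epsilon$ small, we get $F^\perp=0$ and $D_t=F'$.

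The function $\int(F-F^c)\,dt-\ell\mu$ belongs to $H^{s+1}$, so it vanishes at $\pm\infty$. Its derivative is $N_1-N_0$. Hence it equals $\partial^{-1}(N_1-N_0)$, and $\int N_1\,dx=\int N_0\,dx$. This proves that $\mathcal H$ is conserved; at the poles the same holds by continuity. Finally, $(g^{-1}T)_t=Fg^{-1}T$ and $\mathfrak h$ is abelian, which gives (2.3). ∎

**Lemma 2.2.** *Let $m\ge1$, $\nu=3m+1$ and $\eta=\min(\pi/3\nu,\pi/4h)$. Let $f$ be holomorphic on $|z|\le r^3$ with values in a Banach space. Suppose that $\|f\|\le\exp(Cr^{3m})$ on this disc, and that $\|f\|\le\delta$ on $\Omega_\eta\cap\{r\le|z|\le r^3\}$, where $\delta\ge1/r$. If $r\ge r_0(C,m)$, then $\|f(0)\|\le e^2\delta$.*

Proof: Let $z_0\in\Sigma$ with $|z_0|=r^2$. On the region $r\le|z|\le r^3$, $|\arg(z/z_0)|\le\eta$, consider the harmonic function
$$
G(z)=\operatorname{Re}\big[(z/z_0)^\nu+(z_0/z)^\nu\big].
$$
It is positive, and at least $r^\nu/2$ on the two arcs. For large $r$ the subharmonic function $\log(\|f\|/\delta)-G$ is therefore nonpositive on the boundary, hence throughout the region. Since $G\le2$ where $|z|=r^2$, we obtain $\|f\|\le e^2\delta$ on that whole circle. Now apply the maximum principle. ∎

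**Theorem 2.3.** *Given $s>-1/2$, $M$ and $m\ge1$, there are $C$ and $\rho_0$ with the following property. Consider a chain from $w_0$ to $w_1$ along which $|c|,\|w\|_s\le M$. Suppose that $\rho\ge\rho_0$, that there are no poles in $|z|\le\rho$, and that on this disc*
$$
\int\|B\|_{\mathcal A}\,dt\le\rho^m,\qquad |\Theta(z)|\le\rho^{-1}.
$$
*Then $\|w_1-w_0\|_{s-\gamma}\le C\rho^{-\gamma/3}$.*

Proof: Put $r=\rho^{1/3}$ and take $\eta$ from Lemma 2.2. The differential equation for $T$ shows that $T$ is holomorphic on $|z|\le\rho$ with values in $\mathcal A$, and that $\|T-I\|_{\mathcal A}\le\exp(Cr^{3m})$.

For large $r$, (2.3) holds on $\Omega_\eta\cap\{r\le|z|\le r^3\}$. On that set $\ell=O(1/r)$. By (1.8), the quantities $g_i^{\pm1}-I$, $\Theta$ and $\partial^{-1}N_i$ are all $O(r^{-\gamma})$ in $\mathcal A$.

We first bound $\mu$ when $c\ne0$. Suppose that $|\mu(x)|\le1$ in operator norm at some point $x$. Lemma 2.2 applies to the matrix $T(x,z)-I$ and gives $|T(x,0)-I|\le Cr^{-\gamma}$. Since $|e^\mu-I|\ge|\mu|/4$ for $|\mu|\le1$, it follows from (2.2) that $|\mu(x)|\le1/2$ if $r$ is large. But $\mu$ is continuous and vanishes at infinity, so $|\mu|\le1/2$ everywhere. By (2.2), $\|\mu\|_{\mathcal A}\le C$.

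We may now apply Lemma 2.2 in the space $\mathcal A$. It gives
$$
\|T(\cdot,0)-I\|_{\mathcal A}\le Cr^{-\gamma}. \tag{2.4}
$$
Set $z=0$. By (2.1), the function $S=T'-qT+Tq_0$ satisfies $S_t=BS$ along the chain. It vanishes initially, so it vanishes at the end. Since $T(x,0)$ commutes with $c$, this says that
$$
w_1-w_0=T'-w_1(T-I)+(T-I)w_0 .
$$
By (2.4), each term on the right is $O(r^{-\gamma})$ in $H^{s-\gamma}$. ∎

Letting $\rho\to\infty$ we obtain:

**Corollary 2.4.** *If the matrices $B$ of a chain are polynomials in $z$ and $\Theta\equiv0$, then $w_1=w_0$.*

## 3. A priori estimates.

Let $p$ be a multiple of $4h$. For $\kappa\ge1$ the roots of $\zeta^p=-\kappa^p$ lie in $\Omega_{\pi/p}$. We write $\operatorname{Av}_\kappa f$ for the mean of $f$ over these $p$ points.

The mean annihilates every power $\zeta^j$ for which $p$ does not divide $j$. Suppose that $f$ is holomorphic for $|\zeta|\ge\rho$, with a pole of order less than $p$ at infinity and constant term $f_0$. Cauchy's estimates then give
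$$
|\operatorname{Av}_\kappa f-f_0|\le2(\rho/\kappa)^p\max_{|\zeta|=\rho}|f|,\qquad \kappa\ge2\rho. \tag{3.1}
$$

When $c=0$, the linear terms of $U$ and $Z$ are $(\partial-zA)^{-1}w$ and $-w/2$. The quadratic part $\mathcal Q$ of $\mathcal H$ and its mean are then
$$
\mathcal Q=\int\big\langle(1-z^{-1}A^{-1}\partial)^{-1}w,w\big\rangle dx,\qquad
\operatorname{Av}_\kappa\mathcal Q=\int\big\langle(1+\kappa^{-p}A^{-p}\partial^p)^{-1}w,w\big\rangle dx . \tag{3.2}
$$
For general $c$ we keep this definition of $\mathcal Q$ and write $\mathcal H=\mathcal Q+\mathcal E$. Here $\mathcal E=\sum_{j\ge2}\mathcal E_j$, with $\mathcal E_j$ homogeneous of degree $j$ in $w$.

Let $-1/2<s\le0$. By (1.5) with $t=-2s$, we have $|\mathcal H|\le C|z|^{-2s}\|w\|_s^2$ on the complex ball (1.6). Cauchy's estimates in $w$, together with the bounds on $P-I$ and $\Lambda-zJ$, give
$$
|\mathcal E_2|\le C|c||z|^{-2s-1}\|w\|_s^2,\qquad
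|\mathcal E_j|\le C|z|^{-2s}\big(C|z|^{-\gamma}\|w\|_s\big)^{j-2}\|w\|_s^2\quad(j\ge3). \tag{3.3}
$$
If $w\in L^2$, it follows that $\mathcal H\to\int\langle w,w\rangle dx$ as $z\to\infty$ in $\Omega_\eta$. So *$\int\langle w,w\rangle dx$ is constant along every chain in $L^2$.*

The next lemma allows complex potentials, for use in §6.

**Lemma 3.1.** *Let $0\le s\le s'\le s+1/32$. Suppose that $w_0$ and $w$ are joined by a chain in $L^2$ that stays in the ball of radius $M$. Suppose also that $|c|$, $\|w_0\|_s$, $\|w\|_s$ and $\|\operatorname{Im}w\|_{s+1/4}$ are at most $M$. Then for $K\ge1$,*
$$
\int_{|\xi|>K}|\xi|^{2s'}|\hat w|^2d\xi\le C_0\int\min(1,|\xi|/K)\,|\xi|^{2s'}|\hat w_0|^2d\xi+C(M)K^{-1/16}, \tag{3.4}
$$
*where $C_0$ does not depend on $M$.*

Proof: Put $\vartheta=1/(16s+2)$ and take $p\ge(2s+1)/\vartheta$. We first show that for large $\kappa$,
$$
|\operatorname{Av}_\kappa\mathcal E(w)|\le C(M)\kappa^{-2s-1/8}\qquad\text{if }\|w\|_s\le M. \tag{3.5}
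$$
We use (3.3) in $L^2$, where $\gamma=1/4$. The terms with $j>8s+6$ contribute $O(\kappa^{-2s-1})$. Each remaining $\mathcal E_j$ comes from a symmetric $j$-linear form on $L^2$ of norm $O(|z|^{-1/4})$. Split each argument into its parts with frequencies below and above $\kappa_1=\kappa^{1-\vartheta}$.

The terms with at least two high frequency arguments are $O(\kappa^{-1/4}\kappa_1^{-2s})$, which is $O(\kappa^{-2s-1/8})$.

Consider a term with at most one. By (1.9) it is the integral of a finite sum of expressions built from the arguments by constant linear maps, products, and the multipliers $\nabla^{-1}$ and $(\partial-zA)^{-1}$. The frequencies of the arguments add up to zero. Hence we may cut off the high frequency argument to $|\xi|\le j\kappa_1$, and then every multiplier to $|\xi|\le2j\kappa_1$.

The truncated multipliers are holomorphic and satisfy (1.5) for $|z|\ge C\kappa_1$, *in all directions*. So the term is holomorphic there and is $O(|z|^{-1/4})$. Its constant term is zero, and by (3.1) its mean is $O(\kappa^{-p\vartheta})$. This proves (3.5).

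Now put
$$
Q_\kappa(w)=\int\langle w,w\rangle dx-\operatorname{Av}_\kappa\mathcal Q,\qquad e_\kappa(w)=\int\frac{\xi^p}{\kappa^p+\xi^p}|\hat w|^2d\xi .
$$
By (3.2) and Lemma 1.1, these are comparable on real functions. For complex $w$ we have $\operatorname{Re}Q_\kappa(w)=Q_\kappa(\operatorname{Re}w)-Q_\kappa(\operatorname{Im}w)$. The quantity $Q_\kappa-\operatorname{Av}_\kappa\mathcal E$ is conserved, and $e_\kappa(\operatorname{Im}w)=O(\kappa^{-2s-1/2})$. Hence
$$
e_\kappa(w)\le C_0e_\kappa(w_0)+C(M)\kappa^{-2s-1/8}.
$$
After enlarging $C(M)$, this holds for all $\kappa\ge1$. If $s'=0$, take $\kappa=K$. Otherwise multiply by $\kappa^{2s'-1}$ and integrate over $\kappa\ge K$. Since $p\ge2s'+1$, we obtain (3.4). ∎

A bounded subset of $H^s$ is *equicontinuous* if $\int_{|\xi|>K}|\xi|^{2s}|\hat w|^2d\xi\to0$ uniformly on it as $K\to\infty$.

**Theorem 3.2.** *Let $s>-1/2$. Along any chain of real potentials in $H^s$ starting from $w_0$ with $\|w_0\|_s\le M$, we have $\|w\|_s\le C(s,c,M)$. All such chains that start in a given compact set remain in one equicontinuous set.*

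Proof: For $s\ge0$, begin with the conservation of the $L^2$ norm and apply Lemma 3.1 finitely many times.

Let $s<0$. The dilation $q\to\theta q(\theta x)$, $B\to B(t,\theta x,z/\theta)$ takes chains to chains. For $\theta\le1$ it multiplies $\|w\|_s$ by at most $\theta^{s+1/2}$. So we may assume that $|c|+\|w_0\|_s$ is as small as we wish. Take $p=4h$. As long as $\|w\|_s$ remains small, the quantities
$$
I_K=\int_K^\infty\kappa^{2s-1}\operatorname{Av}_\kappa\mathcal H\,d\kappa,\qquad K\ge1,
$$
are defined and conserved.

By (3.2) and Lemma 1.1, the contribution of $\mathcal Q$ to $I_K$ is comparable to $\int(K+|\xi|)^{2s}|\hat w|^2d\xi$. By (3.3), the contribution of $\mathcal E$ is at most $CK^{-\gamma}(|c|+\|w\|_s)\|w\|_s^2$. Thus $I_1$ is comparable to $\|w\|_s^2$, and by continuity $w$ remains small along the whole chain. Letting $K\to\infty$ gives equicontinuity. ∎

## 4. Well-posedness; the modified flows.

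For use in §6 we allow a shift $\lambda\in\mathbb C$ of the spectral parameter. We consider
$$
w_t=X(w)=B'-[zJ+q,B],\qquad B=\big((z^h+\lambda)^{k/h}R\big)_+ . \tag{4.1}
$$
Here $X$ is the bracket of $J$ with the coefficient of $z^{-1}$ in $(z^h+\lambda)^{k/h}R$. For $\lambda=0$ this is (1.2).

Take $p\ge k+3$ and define
$$
\phi(\zeta)=\zeta(1-\lambda\zeta^{-h})^{1/h},\qquad S(\zeta)=\zeta^{k+1}\phi'(\zeta)R(\phi(\zeta)),
$$
$$
B_\kappa(z)=\operatorname{Av}_\kappa\frac{S(\zeta)}{\phi(\zeta)-z},\qquad X_\kappa=\operatorname{Av}_\kappa[J,S(\zeta)]. \tag{4.2}
$$
For large $\kappa$ the points $\phi(\zeta)$ lie in $\Omega_{\pi/2p}$, so Lemma 1.2 applies.

**Lemma 4.1.** *Let $s>-1/2$ and $|c|,\|w\|_s\le M$, and let $\kappa$ be large, depending on $M$.*

(i) *$X_\kappa$ is a bounded Lipschitz vector field on this ball of $H^s$. Its integral curves are Lax paths with matrix $B_\kappa$. It is real if $q$ is real and $\lambda=0$.*

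(ii) *For $|z|\le\rho=\kappa^{1/2}$ we have $\|B_\kappa\|_{\mathcal A}\le C\rho^{2k}$ and $|B_\kappa^c-B^c|\le C\rho^{-3}$.*

(iii) *$X_\kappa\to X$ in $L^2$ as $\kappa\to\infty$, uniformly on bounded subsets of $H^\infty$.*

Proof: The equation for $R$ gives $S'-[zJ+q,S]=(\phi-z)[J,S]$, where the prime on $S$ denotes $\partial$. Hence $X_\kappa=B_\kappa'-[zJ+q,B_\kappa]$.

By (1.10), $S(\omega\zeta)=\omega\sigma S(\zeta)$. So $X_\kappa$ takes values in $V_{\mathbb C}$, and $B_\kappa(0)$ has degree $0$. The constant part of $X_\kappa$ is $-[c,B_\kappa^c(0)]=0$. Reality also follows from (1.10). By Lemma 1.2, $X_\kappa$ is analytic and bounded on the ball of radius $2M$. This proves (i).

The first bound in (ii) follows from (1.8). For the second, note that $S^c(\zeta)/(\phi(\zeta)-z)$ is holomorphic for $|\zeta|\ge2\rho$ and is $O(|\zeta|^k)$ there. Its constant term is an integral over a large circle, and the change of variable $y=\phi(\zeta)$ turns that integral into
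$$
\frac1{2\pi i}\oint\frac{(y^h+\lambda)^{k/h}R^c(y)}{y-z}\,dy=B^c(z).
$$
By (3.1) the error is $O(\rho^{k-p})$.

For (iii), Lemma 1.2 gives an asymptotic expansion of $S$ in the powers $\zeta^{k+1},\zeta^k,\dots$. Since $p>k+1$, the mean of $S$ tends to the constant term. By the same change of variable, that term is the coefficient of $z^{-1}$ in $(z^h+\lambda)^{k/h}R$. ∎

Let $w_\kappa(t)$ be the integral curve of $X_\kappa$ through $w_0$. Suppose that $w_\kappa$ and $w_{2\kappa}$ remain in the ball of radius $M$ up to a time $t$ with $|t|\le\tau$. Run the first curve backwards and the second forwards. This is a chain with phase $t(B^c_{2\kappa}-B^c_\kappa)$. By Lemma 4.1(ii), Theorem 2.3 applies with $\rho=\kappa^{1/2}$ and $m=2k+1$. Thus
$$
\|w_{2\kappa}(t)-w_\kappa(t)\|_{s-\gamma}\le C(M)\kappa^{-\gamma/6},\qquad \kappa\ge\kappa_0(M,\tau). \tag{4.3}
$$

**Theorem 4.2.** *Let $c$ be real, $k\ge1$, and $b\in\mathfrak h\cap\mathfrak g_k$.*

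(i) *For every real $w_0\in H^\infty$, (1.2) has a solution $q=c+\Phi^tw_0$ with $\Phi^tw_0$ in $C(\mathbb R;H^\infty)$. On any time interval it is the only solution with this initial value for which $w$ is continuous in $H^k$.*

(ii) *For every $s>-1/2$, $\Phi$ extends to a continuous map $\mathbb R\times H^s\to H^s$ on real potentials. Moreover $\sup_t\|\Phi^tw_0\|_s$ is bounded on bounded sets of data.*

(iii) *The maps $\Phi^t$ form a group, and the groups belonging to different $k$ and $b$ commute. They conserve $\mathcal H(z;w)$ for all sufficiently large $z$ in each $\Omega_\eta$.*

Proof: Take $\lambda=0$ and let $w_0$ range over a bounded set of $H^s$. The bound in Theorem 3.2 does not depend on $\kappa$. Hence for large $\kappa$ the curves $w_\kappa$ exist for all time and stay in a fixed ball.

By (4.3), the curves with $\kappa=2^j$ converge in $H^{s-\gamma}$, uniformly for bounded $t$ and $w_0$. The limit $\Phi^tw_0$ is therefore a continuous function of $(t,w_0)\in\mathbb R\times H^s$ with values in $H^{s-\gamma}$.

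If $w_0$ ranges over a compact set, then all the curves and their limits lie in one equicontinuous set. On such a set the topologies of $H^{s-\gamma}$ and $H^s$ agree. Since a convergent sequence together with its limit is compact, both the convergence and the continuity hold in $H^s$. The bound and the conservation of $\mathcal H$ pass to the limit.

If $w_0\in H^\infty$, this applies for every $s$. By Lemma 4.1(iii) we may pass to the limit in $w_\kappa(t)=w_0+\int_0^tX_\kappa(w_\kappa)\,dt'$. So $\Phi^tw_0$ solves (1.2).

The coefficient $R_j$ contains at most $j-1$ derivatives of $q$. Hence any solution that is continuous in $H^k$ is a Lax path in $L^2$. Two solutions with the same data form a chain with zero phase, and they coincide by Corollary 2.4. This gives uniqueness and the group law for smooth data.

For two flows, the commutator $\Phi_1^t\Phi_2^{t'}\Phi_1^{-t}\Phi_2^{-t'}$ applied to smooth data is also a chain with zero phase. So it is the identity. Both identities extend to $H^s$ by continuity. ∎

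## 5. The Miura transformation.

From now on we work in example (a), with $b=J^k$ and $v_j=c_j+w_j$. Put
$$
\mathcal M(w)=(\partial-v_n)\cdots(\partial-v_1)-(\partial-c_n)\cdots(\partial-c_1)=\sum_{j=0}^{n-2}u_j\partial^j .
$$
We identify such an operator with its coefficients and measure it in
$$
E^s=\prod_{j=0}^{n-2}H^{s+1+j-n};\qquad\text{thus}\quad E^{n/2-1}=\prod_{j=0}^{n-2}H^{j-n/2}.
$$

Let $L=(\partial-v_n)\cdots(\partial-v_1)+\lambda$. For smooth $w$, the flow (4.1) satisfies
$$
d\mathcal M(w)X(w)=[L_+^{k/n},L]. \tag{5.1}
$$
For $\lambda=0$ this is the classical theorem that the Miura map takes the modified flows to the Gel'fand–Dikii flows [KW], [DS]. The general case follows by expanding both fractional powers in the binomial series.

**Lemma 5.1.** *Let $s\ge n/2-1$; the potential may be complex.*

(i) *$\mathcal M$ is a continuous polynomial in $c$ and $w\in H^s$, with values in $E^s$.*

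(ii) *If $\mathcal M(w)\in E^{s'}$ with $s'>s$, then $w\in H^{s'}$. If $\mathcal M(w)$ is real, then $\|\operatorname{Im}w\|_{s+1/4}$ is bounded in terms of $|c|$ and $\|w\|_s$.*

(iii) *If the $c_j$ have distinct real parts, then $\mathcal M$ is a diffeomorphism of $H^s$ onto an open subset of $E^s$.*

Proof: We begin with the following statement.

(∗) *If $s\ge0$ and $2s\ge m-1$, a monomial of weight $m+1$ in $w$ and its derivatives maps $H^s$ continuously to $H^{s-m}$. If it is nonlinear, it maps $H^s$ continuously to $H^{s-m+1/4}$.*

Indeed, a nonlinear monomial is a product of monomials of weights $m_1+1$ and $m_2+1$ with $m_1+m_2=m-1$. So (∗) follows from (1.3) by induction.

Since $u_j$ has weight $n-j$ in $c$ and $w$, we obtain (i). We also obtain
$$
u_j=\partial^{n-1-j}(\Xi w)_j+r_j, \tag{5.2}
$$
where $r$ is a continuous polynomial with values in $E^{s+1/4}$, and $\Xi:V\to\mathbb R^{n-1}$ is a real linear map. Evaluating the linear part at $c=0$ on $w=e^xf$, with $f$ constant, gives
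$$
\sum_j(\Xi f)_j\nu^j=-\sum_lf_l(\nu+1)^{n-l}\nu^{l-1}.
$$
The polynomials on the right are linearly independent, so $\Xi$ is invertible. Now (ii) follows from (5.2), by iteration and by taking imaginary parts.

For (iii), let $\operatorname{Re}\alpha\ne0$, $f\in H^s$, and $-s-1\le t\le s$. By (1.3), $\partial-\alpha-f$ maps $H^{t+1}$ to $H^t$. It is injective, because its null solution $\exp(\alpha x+\int_0^xf)$ grows exponentially in one direction. Also by (1.3), the factored and the expanded forms of $L$ both map $H^{s+1}_{loc}$ to $H^{s+1-n}_{loc}$, and they agree by density.

Suppose that $\mathcal M(w)=\mathcal M(\tilde w)$. Applying both products to $\exp\int_0^x\tilde v_1$ gives
$$
(\partial+\tilde v_1-v_n)\cdots(\partial+\tilde v_1-v_2)(\tilde w_1-w_1)=0 .
$$
Each factor is injective, so $\tilde w_1=w_1$. We cancel the factor $\partial-v_1$, which maps $H^{s+1}_{loc}$ onto $H^s_{loc}$, and repeat. Thus $\mathcal M$ is injective.

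The same argument, applied to
$$
d\mathcal M(w)f=-\sum_j(\partial-v_n)\cdots(\partial-v_{j+1})f_j(\partial-v_{j-1})\cdots(\partial-v_1),
$$
shows that $d\mathcal M(w)$ is injective. It also shows that the symbol of $d\mathcal M(0)$ is invertible at every real frequency. In view of (5.2), $d\mathcal M(0)$ is an isomorphism.

For $w\in C_c^\infty$, the operator $d\mathcal M(w)-d\mathcal M(0)$ is compact by (5.2) and Rellich's theorem. By continuity it is compact for every $w$. So $d\mathcal M(w)$ is an isomorphism, and (iii) follows. ∎

A real operator need not have real factors. We shall therefore factor $L-i$, and we must know that the approximate flows keep $L$ real. This was the purpose of the shift in (4.2).

**Lemma 5.2.** *Let $s\ge n/2-1$ and let the $c_j$ have distinct real parts. Suppose that $L_0=\prod(\partial-c_j)+\lambda$ and $\mathcal M(w)$ are real. Then $d\mathcal M(w)X_\kappa(w)$ is real if $\kappa$ is large, depending on $|c|$ and $\|w\|_s$.*

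Proof: By Lemma 5.1 and continuity we may assume that $w\in H^\infty$. Let $\pi_l$ be the spectral projection of $J$ for the eigenvalue $\omega^l$, and put $\Gamma(z)=g\pi_0g^{-1}$. Here $\sigma$ is conjugation by a diagonal matrix, and $\sigma\pi_l=\pi_{l-1}$. Hence $R(z)=\sum_l\omega^{lk}\sigma^{-l}\Gamma(\omega^lz)$. The $n$ terms contribute equally to the diagonal matrix $X_\kappa$, so
$$
X_\kappa=n\operatorname{Av}_\kappa\zeta^{k+1}\phi'(\zeta)\operatorname{diag}[J,\Gamma(\phi(\zeta))].
$$

Fix $\zeta$ and put $z=\phi(\zeta)$. By (1.7), $\Psi=g\exp(x\Lambda+\int_0^xD)$ solves $\Psi'=(zJ+q)\Psi$, and $\Gamma=\Psi\pi_0\Psi^{-1}$. Thus $\Gamma_{ij}=\psi_i\psi_j^*$, where
$$
(\partial-v_j)\psi_j=z\psi_{j+1},\qquad(-\partial-v_j)\psi_j^*=z\psi_{j-1}^*,\qquad\sum\psi_j\psi_j^*=1 .
$$
The formal pseudodifferential operators $G_j=\psi_j\partial^{-1}\psi_{j-1}^*$ satisfy
$$
G_{j+1}(\partial-v_j)-(\partial-v_j)G_j=\psi_{j+1}\psi_j^*-\psi_j\psi_{j-1}^*=[J,\Gamma]_{jj}.
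$$
So the sum which gives $d\mathcal M(w)\operatorname{diag}[J,\Gamma]$ telescopes to $[L,G_1]$.

Put $y=\psi_1$ and $y^*=z^{1-n}\psi_n^*$. Since $z^{n-1}\phi'(\zeta)=\zeta^{n-1}$, we obtain
$$
d\mathcal M(w)X_\kappa=n\operatorname{Av}_\kappa\zeta^{k+n}[L,y\partial^{-1}y^*]. \tag{5.3}
$$
Here $Ly=\zeta^ny$ and $L^\dagger y^*=\zeta^ny^*$, where $L^\dagger$ is the transpose. The condition $\sum\psi_j\psi_j^*=1$ says that $W(y,y^*)=1$, where $W$ is the bilinear differential expression defined by $\partial W(f_1,f_2)=f_2Lf_1-f_1L^\dagger f_2$.

The eigenvalues of $\Lambda$ are the roots of $L_0(\nu)=\zeta^n$, and they have distinct real parts. The one belonging to $\pi_0$ is the root $\nu_0$ nearest to $\zeta$. Since $g^{\pm1}$ is bounded and $D\in L^2$, the solution $y$ is determined up to a constant factor by the condition
$$
|(y,y',\dots,y^{(n-1)})|=\exp(x\operatorname{Re}\nu_0+o(|x|))\qquad\text{as }x\to\pm\infty .
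$$
The same holds for $y^*$, with $-\nu_0$ in place of $\nu_0$.

Thus $y\partial^{-1}y^*$ depends only on $L$ and $\zeta$. When $L$ is real, it goes over to its conjugate when $\zeta$ does. The set $\zeta^p=-\kappa^p$ is invariant under conjugation, so (5.3) is real. ∎

## 6. Well-posedness of the Gel'fand–Dikii flows.

We may now treat (1.1) for arbitrary real data.

**Theorem 6.1.** *Let $n$, $k$, $L_0$ be as in (1.1), and let $s\ge n/2-1$ and $M>0$. There is $\tau>0$ such that, for every real $u(0)\in H^\infty$ with $\|u(0)\|_{E^s}<M$, equation (1.1) has a unique solution in $C([-\tau,\tau];H^\infty)$. The solution map extends continuously from the real ball $\|u(0)\|_{E^s}<M$ to $C([-\tau,\tau];E^s)$.*

Proof: The dilation $x\to\theta x$, $t\to\theta^kt$ preserves (1.1) if the coefficient of $\partial^j$ is multiplied by $\theta^{n-j}$. For $\theta\le1$ it multiplies $\|u\|_{E^s}$ by at most $\theta^{1/2}$, and it takes $L_0$ to an operator that tends to $\partial^n$ as $\theta\to0$.

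Take $\lambda=i$ and write $L_0-i=\prod(\partial-c_j)$. The roots of $\nu^n=i$ have distinct real parts. We apply Lemma 5.1 and the inverse function theorem, with $c$ as a parameter. After one dilation, the $c_j$ have distinct real parts and all our data have the form $\mathcal M(w_0)$ with $\|w_0\|_s\le1$.

Consider the curves $w_\kappa$ in a ball $\|w\|_s\le M_1$, where $M_1$ is to be chosen. By Lemma 5.2, the image of $X_\kappa$ under $\mathcal M$ is tangent to the real subspace of $E^s$. So $\mathcal M(w_\kappa)$ remains real. By Lemma 5.1(ii), we may apply Lemma 3.1 with $s'=s$ as long as the curve stays in the ball. Treating the frequencies $|\xi|\le K$ separately, we get
$$
\|w_\kappa\|_s^2\le C_1+C_1K^{2\gamma}\|w_\kappa-w_0\|_{s-\gamma}^2+C(M_1)K^{-1/16},
$$
where $C_1\ge1$ does not depend on $M_1$. Put $M_1^2=2C_1+2$, and fix $K$ so that the last term is at most 1. Then a curve cannot reach the boundary of the ball while
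$$
\|w_\kappa-w_0\|_{s-\gamma}\le K^{-\gamma}. \tag{6.1}
$$

Choose $\kappa_0$ so large that (4.3) holds for $|t|\le1$ and its right side, summed over $\kappa=2^j\kappa_0$, is less than $K^{-\gamma}/2$. Then choose $\tau\le1$ so small that $w_{\kappa_0}$ moves less than $K^{-\gamma}/2$ in $H^s$ for $|t|\le\tau$.

Suppose that the curves with $\kappa=\kappa_0,\dots,2^{j-1}\kappa_0$ stay in the ball for $|t|\le\tau$. By (4.3), the next one satisfies (6.1) up to its first exit time, so it cannot exit. By induction, all the curves exist and stay in the ball for $|t|\le\tau$.

Lemma 3.1 gives equicontinuity when the data range over a compact set. If $u(0)\in H^\infty$, then $w_0\in H^\infty$. In that case Lemmas 5.1(ii) and 3.1, applied alternately, bound the curves in every $H^{s'}$ on the same time interval.

As in the proof of Theorem 4.2, the curves now converge in $H^s$ to a limit $w$ which depends continuously on $(t,w_0)$. For smooth data it lies in $C([-\tau,\tau];H^\infty)$ and solves (4.1). By (5.1), $u=\mathcal M(w)$ is the required solution.

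Finally, suppose that two smooth solutions agree at some time. After a dilation, their common value lies in the range of $\mathcal M$. By Lemma 5.1 and (5.1), both lift to smooth solutions of (4.1) for nearby times. These lifts coincide by Corollary 2.4. So the set of times at which the two solutions agree is open and closed. ∎

Solutions need not be global [Sa]. They are global if the factorization can be made over the reals.

**Theorem 6.2.** *Let $s\ge n/2-1$, and let $L_0=\prod(\partial-c_j)$ with real $c_j$. Let $\mathcal U\subset E^s$ be the set of all $\mathcal M(w)$ with real $w\in H^s$.*

(i) *For data in $\mathcal U$ and for every $k$, the solution of (1.1) is global, remains in $\mathcal U$, and is bounded in $E^s$ uniformly in time.*

(ii) *If the $c_j$ are distinct, $\mathcal U$ is open and connected and contains all small data. The flows (1.1) act on it as commuting continuous groups.*

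(iii) *If $L_0=\partial^n$, then $\mathcal U$ contains all real Schwartz data for which $L$ is disconjugate in Pólya's sense: $Ly=0$ has real solutions $y_1,\dots,y_n$ whose Wronskians $W_j=W(y_1,\dots,y_j)$ have no zeros.*

Proof: The solution with data $\mathcal M(w_0)$ is $\mathcal M(\Phi^tw_0)$. For smooth $w_0$ this follows from (5.1) and uniqueness, and in general it follows by continuity. So (i) and (ii) follow from Theorem 4.2 and Lemma 5.1.

In (iii), Pólya's factorization [P] is $L=(\partial-v_n)\cdots(\partial-v_1)$, where $v_j=(\log|W_j/W_{j-1}|)'$ and $W_0=1$. Near each end of the line, the $y_j$ differ from linearly independent polynomials by functions that decrease rapidly with all derivatives. So each $W_j$ differs in the same way from a nonzero polynomial. Hence $v_j$ and all its derivatives are $O(1/|x|)$, and $v_j\in H^\infty$. ∎

It remains to show that the exponent $n/2-1$ cannot be lowered. For $n=2$ this is Molinet's theorem [M]. We adapt his idea of exploiting the failure of weak continuity of the Miura map.

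**Theorem 6.3.** *Let $L_0=\partial^n$, $n\ge3$, and $2\le k<n$. There are real data $u^{(m)}(0)$ and $u(0)$ in $C_c^\infty$ such that $u^{(m)}(0)\to u(0)$ in $E^s$ for every $s<n/2-1$, while for every small $t\ne0$ the solutions $u^{(m)}(t)$ fail to converge to $u(t)$, even as distributions.*

Proof: Let $\chi\in C_c^\infty$ be real and nonzero. Define $w^{(m)}$ by
$$
v_1=m^{1-n/2}\chi\cos mx,\qquad v_n=m^{1-n/2}\chi\cos\big(mx+\tfrac\pi2(n-2)\big),\qquad v_2=-v_1-v_n,
$$
with the other entries equal to zero. Put $u^{(m)}(t)=\mathcal M(\Phi^tw^{(m)})$.

The sequence $\Phi^tw^{(m)}$ is bounded in $H^{n/2-1}$ by Theorem 4.2, and it tends to zero in $L^2$ because that norm is conserved. So it tends to zero in $H^{(n-3)/2}$. By (∗), every monomial of weight at most $n-1$ tends to zero as a distribution. In particular,
$$
u_j^{(m)}(t)\to0\qquad\text{for all } t\text{ and all }j\ge1. \tag{6.2}
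$$

The remaining coefficient is $u_0^{(m)}=(\partial-v_n)f$, where $f=(\partial-v_{n-1})\cdots(\partial-v_1)1$ has weight $n-1$. So $\partial f\to0$. At $t=0$ we have
$$
-v_nf=v_n\partial^{n-2}v_1+O(m^{-n/2}),
$$
and this tends weakly to $\chi^2/2$.

The data are bounded in $E^{n/2-1}$ and have a fixed compact support. By Rellich's theorem they converge, in every $E^s$ with $s<n/2-1$, to the coefficients $u(0)$ of $L=\partial^n+\chi^2/2$.

For this operator $L_+^{k/n}=\partial^k$. So the solution given by Theorem 6.1 has $\partial_tu_{k-1}=k\chi\chi'$ at $t=0$. Hence $u_{k-1}(t)\ne0$ for small $t\ne0$, whereas $u^{(m)}_{k-1}(t)\to0$ by (6.2). ∎
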